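\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\conv}{\overline{conv}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Groups of parabolic isometries of proper CAT(0)-spaces]
{Groups of parabolic isometries\\ of proper CAT(0)-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which groups act properly on proper $\CAT(0)$-spaces when parabolic isometries are allowed. Every countable linear group and every countable amenable group is shown to act properly on a proper $\CAT(-1)$-space with at most one ideal point. The same holds for all groups obtained from these by extensions, increasing unions and measure equivalence. We also prove that the fixed point property for complete $\CAT(0)$-spaces is an invariant of measure equivalence.
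\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A proper cocompact action on a $\CAT(0)$-space imposes strong algebraic conditions on a group. For instance, its solvable subgroups are virtually abelian (cf.~\cite{BH}). Such conditions rest on the absence of parabolic isometries.

On a proper space, much rigidity survives in their presence. Fujiwara, Nagano and Shioya \cite{FNS} showed, assuming that the spaces of directions are compact, that the fixed points of a parabolic isometry form a set of Tits radius at most $\pi/2$, with a canonical center if the dimension is finite. By Adams and Ballmann \cite{AdB}, an amenable group preserves a flat or fixes an ideal point. When the full isometry group of the space is cocompact, Caprace and Monod \cite{CM} determined the structure of its closed amenable subgroups. They also showed that neither Thompson's group $F$ nor a group of intermediate growth acts properly on such a space.

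It remains to know which groups occur for a general proper $\CAT(0)$-space. Examples abound once one of the two hypotheses is dropped. Every finitely generated group acts properly on a locally finite hyperbolic graph with one ideal point \cite{GM}, and every group with the Haagerup property acts properly on the infinite-dimensional hyperbolic space (cf.~\cite{CCJJV}). In this paper we keep both the curvature bound and local compactness for a very large class of groups, including many with property (T). The last section treats the main example, the linear groups.

\subsection{Main theorems and examples}

All groups are locally compact and second countable, and countable groups are discrete. Actions are isometric and continuous. An action of $G$ is \emph{proper} if $d(o,go)\to\infty$ as $g\to\infty$ in $G$. We write $X(\infty)$ for the ideal boundary of $X$.

\begin{thm}\label{thm:main}
Let $\mathcal G$ be the smallest class of countable groups that contains
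\begin{enumerate}
\item the countable subgroups of $GL(n,R)$, for all $n$ and all commutative rings $R$,
\item the countable groups with the Haagerup property, in particular the amenable ones,
\item the discrete groups acting properly and cocompactly on proper $\CAT(0)$-spaces,
\end{enumerate}
and is closed under subgroups, increasing unions, extensions and measure equivalence. Then every infinite group in $\mathcal G$ acts properly on a proper $\CAT(-1)$-space $X$ such that $X(\infty)$ is a single point. In particular, all its elements of infinite order are parabolic.
\end{thm}

We deduce this from a criterion. Let $\conv A$ be the closed convex hull of $A$. A complete $\CAT(0)$-space \emph{has compact hulls} if $\conv A$ is compact for every finite subset $A$. Proper spaces and Hilbert spaces have compact hulls, but not all complete $\CAT(0)$-spaces do \cite{Go,L}.

Let $S\subset G$ be compact and $\epsilon>0$. An \emph{$(S,\epsilon)$-triple} $(Y,o,C)$ consists of a complete $\CAT(0)$-space $Y$ with compact hulls and a $G$-action, a point $o\in Y$, and a non-empty closed convex set $C\subset Y$, such that
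\begin{enumerate}
\item[(a)] $d(o,so)\le\epsilon$ for all $s\in S$;
\item[(b)] $d(o,C)\ge1$;
\item[(c)] $go\in C$ for all $g$ outside a compact subset of $G$.
\end{enumerate}
We say that $G$ has \emph{property (C)} if it admits an $(S,\epsilon)$-triple for all $S$ and $\epsilon$. By rescaling, the number $1$ in (b) may be replaced by any positive constant independent of $S$ and $\epsilon$. Compact groups have (C), by the trivial action on $[0,1]$.

We call a function $\chi\colon Y\to\mathbb R$ \emph{semiconcave} if it is continuous, bounded on bounded sets, and $\chi(\gamma(s))-s^2$ is concave for every unit speed geodesic $\gamma$.

\begin{thm}\label{thm:criterion}
For a non-compact group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ has property (C).
\item $G$ acts on a complete $\CAT(0)$-space with compact hulls that carries a semiconcave function tending to $+\infty$ along an orbit.
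\item $G$ acts properly on a proper $\CAT(-1)$-space $X$ with a single ideal point, and for some $o\in X$
\begin{equation}\label{eq:escape}
\bigcap_{A\subset G\ \mathrm{compact}}\conv\bigl((G\setminus A)o\bigr)=\emptyset .
\end{equation}
\end{enumerate}
\end{thm}

A group with the Haagerup property has a unitary representation with almost invariant unit vectors $o$ and with coefficients vanishing at infinity (cf.~\cite{CCJJV}). The half-spaces $C=\{\operatorname{Re}\langle\,\cdot\,,o\rangle\le1/2\}$ show that it has (C). Hence:

\begin{cor}\label{cor:haagerup}
Every locally compact second countable group with the Haagerup property has (C), and acts properly on a proper $\CAT(-1)$-space.
\end{cor}

Unlike the Haagerup property, (C) passes to arbitrary extensions. A subset $A$ of a metric space \emph{has finite growth rate} if $\sum_{a\in A}e^{-\beta d(o,a)}<\infty$ for some $\beta>0$.

\begin{thm}\label{thm:permanence}
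A countable group $G$ has (C) in each of the following cases.
\begin{enumerate}
\item $G$ has a normal subgroup $N$ such that $N$ and $G/N$ have (C).
\item $G$ acts on a proper $\CAT(0)$-space, and some point has an orbit of finite growth rate and a stabilizer with (C).
\item $G$ is an increasing union of subgroups with (C).
\item $G$ is measure equivalent to a countable group with (C).
\end{enumerate}
\end{thm}

No integrability is assumed in (4). The same method applies to arbitrary complete $\CAT(0)$-spaces, and gives a non-linear counterpart of Furman's theorem \cite{Fu} that property (T) is invariant under measure equivalence.

\begin{thm}\label{thm:me}
Each of the following properties of a countable group is invariant under measure equivalence.
\begin{enumerate}
\item Every action on a complete $\CAT(0)$-space has a fixed point.
\item There is a proper action on a complete $\CAT(0)$-space.
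\end{enumerate}
\end{thm}

The following examples show the scope of Theorem \ref{thm:main}.

\begin{exmp}
Grigorchuk's group is amenable, and Thompson's groups $F$, $T$, $V$ have the Haagerup property \cite{Fa}. They are therefore discrete groups of isometries of proper $\CAT(-1)$-spaces, so the cocompactness hypothesis in the results of \cite{CM} above cannot be removed. Grigorchuk's group has a fixed point on every complete finite-dimensional $\CAT(0)$-space \cite{IK}. Here finite dimension cannot be replaced by local compactness.
\end{exmp}

\begin{exmp}
The group $SL(3,\mathbb Z[t])$ contains the infinite Kazhdan group $SL(3,\mathbb Z)$ and free abelian groups of every rank. It acts properly on no Hilbert space, on no real hyperbolic space of any dimension, and on no finite-dimensional proper $\CAT(0)$-space. It does act properly on a proper $\CAT(-1)$-space.
\end{exmp}

\begin{exmp}
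Arzhantseva and Tessera \cite{AT} found a finitely generated group, with abelian normal subgroup and Haagerup quotient, that does not embed coarsely into a Hilbert space. This group belongs to $\mathcal G$.
\end{exmp}

\begin{rem}
These results stop short of describing all groups that act properly on proper $\CAT(0)$-spaces. We do not know whether each such group has (C). The difficulty is \eqref{eq:escape}: without a lower curvature bound, small neighborhoods of an ideal point can have large convex hulls \cite{An}.
\end{rem}

\subsection{Key ideas of the proofs}

For Theorem \ref{thm:criterion} we take the $\ell^2$-product $Y$ of a sequence of triples, as in the usual construction of a proper affine action from the Haagerup property. We then regard $Y$ as a horosphere in a $\CAT(-1)$-space, and let $X$ be the closed convex hull of an orbit. The main point is that $X$ is locally compact. When $Y$ is a Hilbert space, this can be seen from Mazur's compactness theorem in the Klein model, a device used by Monod and Py \cite{MP} for other actions. In general there is no linear model. We replace it by a family of convex sets built from semiconcave functions (Proposition \ref{prop:proper}).

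For an extension, the obvious candidate is a product of copies of an $N$-space indexed by $G/N$, but the displacements in it are infinite. We warp the copies over a $G/N$-space so that all but finitely many collapse at each orbit point. Several convex warping functions together may create positive curvature. Adding a common linear term to all of them prevents this (Lemma \ref{lem:warp}).

For measure equivalence we use the $L^2$-induction of $\CAT(0)$-spaces (cf.~\cite{Mo}). We apply it to a Euclidean cone, where orbits are bounded, and so need no integrability.

For linear groups we specialize the matrix entries to local fields, an idea going back to Alperin and Shalen \cite{AS} and to Guentner, Higson and Weinberger \cite{GHW}. We choose the specialization at random. This avoids buildings that are not locally finite.

\section{Preliminaries}

We refer to \cite{BH} for $\CAT(\kappa)$-spaces, and write $r_+:=\max\{r,0\}$. In a complete $\CAT(0)$-space, the distance to a non-empty closed convex set is convex, and the nearest point projection is $1$-Lipschitz. Since geodesics are unique, the image of a $1$-Lipschitz retraction is convex.

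Let $Y$ and $Y_1,Y_2,\dots$ be complete $\CAT(0)$-spaces. The following are again complete $\CAT(0)$-spaces.

The \emph{Euclidean cone} $K(Y)$ is $[0,\infty)\times Y$, with $\{0\}\times Y$ collapsed to a vertex, and with
\[
d\bigl((r,x),(r',x')\bigr)^2=r^2+r'^2-2rr'\cos\min\{d(x,x'),\pi\}
\]
(Theorem II.3.14 in \cite{BH}). If $C\subset Y$ is closed and convex, so is $K(C)$.

The \emph{$\ell^2$-product} of the pointed spaces $(Y_k,o_k)$ consists of the sequences $(x_k)$ with $\sum d(x_k,o_k)^2<\infty$, and $d(x,x')^2=\sum d(x_k,x_k')^2$.

If $Y$ is separable and $(\Omega,\mu)$ is a probability space, $L^2(\Omega,Y)$ is the space of square integrable maps, with $d(f,f')^2=\int d(f(\omega),f'(\omega))^2\,d\mu$ (cf.~\cite{Mo}). In these last two spaces, geodesics are taken coordinatewise.

\begin{lem}\label{lem:hulls}
\begin{enumerate}
\item If $Y$ has compact hulls, then $\conv A$ is compact for every compact $A\subset Y$.
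\item Suppose that for each finite $A\subset Y$ and each $r>0$, the set $A$ lies in the $r$-neighborhood of a closed convex subset with compact hulls. Then $Y$ has compact hulls.
\item Having compact hulls passes to Euclidean cones, $\ell^2$-products and $L^2$-spaces.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) and (2), for every $r>0$ the set $A$ lies in the closed $r$-neighborhood of a compact convex set. This neighborhood is convex, so it contains $\conv A$. Thus $\conv A$ is totally bounded.

We prove (3). A finite subset of $K(Y)$ lies in the cone over a compact convex set, and this cone is proper. A finite subset of an $\ell^2$-product lies in the product of the hulls of its projections. These hulls are compact and their diameters are square summable, so their product is compact. Finitely many points of $L^2(\Omega,Y)$ are approximated by maps constant on the parts of one finite partition. Such maps form a convex subset isometric to a finite product of rescaled copies of $Y$, so (2) applies.
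\end{proof}

For a continuous function $f>0$ on a length space $B$, the \emph{warped product} $B\times_fY$ is $B\times Y$ with the length metric in which a Lipschitz curve $(b,x)$ has speed $(|b'|^2+f(b)^2|x'|^2)^{1/2}$. We use two results of Alexander and Bishop.

\begin{thm}[\cite{AB1,AB2}]\label{thm:AB}
Let $B$ and $Y$ be complete $\CAT(0)$-spaces.
\begin{enumerate}
\item If $f\colon B\to(0,\infty)$ is continuous and convex, then $B\times_fY$ is a complete $\CAT(0)$-space.
\item $\mathbb R\times_{e^{-t}}Y$ is a complete $\CAT(-1)$-space.
\end{enumerate}
\end{thm}

We call the space in (2) the \emph{parabolic cone} $P(Y)$. We write its points as $(x,r)$, where $x\in Y$ and $r=e^t$ is the \emph{height}. Isometries of $Y$ act on $P(Y)$ preserving the height. For a geodesic segment $\gamma$ in $Y$, the projection onto $\gamma$ induces a $1$-Lipschitz retraction of $P(Y)$ onto $\gamma\times(0,\infty)$. This set is therefore convex, and isometric to a vertical strip in the hyperbolic upper half-plane. In particular,
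\begin{equation}\label{eq:cosh}
\cosh d\bigl((x,r),(x',r')\bigr)=1+\frac{d(x,x')^2+(r-r')^2}{2rr'}.
\end{equation}
A geodesic segment of $P(Y)$ is either vertical, or a reparametrization of a curve $s\mapsto(\gamma(s),r(s))$, where $\gamma$ is a unit speed geodesic and
\begin{equation}\label{eq:circle}
r(s)^2+(s-s_0)^2=\rho^2
\end{equation}
for some constants $s_0$ and $\rho$.

\section{Convex hulls in parabolic cones}

This section contains the proof of Theorem \ref{thm:criterion}. Let $Y$ be a complete $\CAT(0)$-space.

\subsection{Semiconcave functions}

\begin{lem}\label{lem:semi}
\begin{enumerate}
\item If $u\colon Y\to\mathbb R$ is convex and $1$-Lipschitz and $a\in\mathbb R$, then $(a-u)_+^2$ is semiconcave.
\item Let $o\in Y$, and let $A\subset Y$ be non-empty and of finite growth rate. There are $c>0$ and a Lipschitz semiconcave function $\chi$ with $\chi(a)\ge c\,d(o,a)$ for all $a\in A$. It is invariant under every isometry that fixes $o$ and preserves $A$.
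\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be a unit speed geodesic and $s_0$ an interior parameter. It suffices to bound the function along $\gamma$ from above by $\ell(s)+(s-s_0)^2$, with $\ell$ affine and with equality at $s_0$.

(1): The function $\varphi(r):=r_+^2$ is non-decreasing and satisfies
\[
\varphi(r')\le\varphi(r)+\varphi'(r)(r'-r)+(r'-r)^2 .
\]
The function $v:=a-u\circ\gamma$ is concave and $1$-Lipschitz, so $v(s)\le v(s_0)+p(s-s_0)$ for some $|p|\le1$. Combining these gives the bound.

(2): Take $\beta>0$ with $\sum_{a\in A}e^{-\beta d(o,a)}<\infty$, and set
\[
\chi_0(x):=\log\sum_{a\in A}\exp\bigl(\beta d(o,a)-2\beta d(x,a)\bigr).
\]
This function is finite and $2\beta$-Lipschitz, has the stated invariance, and satisfies $\chi_0(a)\ge\beta d(o,a)$. Each exponent is concave along $\gamma$. Hence
\[
\chi_0(\gamma(s))\le h(s):=\log\sum_a w_ae^{p_a(s-s_0)},
\]
with equality at $s_0$, where $w_a>0$ and $|p_a|\le2\beta$. The number $h''(s)$ is the variance of $p_a$ for a probability measure on $A$, so $h''\le4\beta^2$. We take $\chi:=\chi_0/(2\beta^2)$.
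\end{proof}

\begin{lem}\label{lem:convex}
If $\chi$ is semiconcave and $k\in\mathbb R$, then
\[
C(\chi,k):=\{\,(x,r)\in P(Y)\mid r^2+\chi(x)\ge k\,\}
\]
is closed and convex. Its distance from any given point tends to infinity with $k$.
\end{lem}

\begin{proof}
The function $r^2+\chi(x)$ is monotone on vertical geodesics. On any other geodesic it is concave in the parameter $s$, by \eqref{eq:circle}. By \eqref{eq:cosh}, it is bounded on bounded sets.
\end{proof}

\subsection{Local compactness}

\begin{prop}\label{prop:proper}
Suppose that $Y$ has compact hulls. Let $\chi$ be semiconcave, and let $A\subset Y$ be a non-empty set such that $A_k:=\{x\in A\mid\chi(x)\le k\}$ is relatively compact for every $k$. Then $X:=\conv(A\times\{1\})\subset P(Y)$ is proper and has at most one ideal point.
\end{prop}

\begin{proof}
After adding a constant, $\chi\ge0$ on $A$. For large $a>0$, the set $K_a:=\conv A_{a^2}$ is non-empty, and compact by Lemma \ref{lem:hulls}(1). By Lemma \ref{lem:semi}(1), the function
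\[
\chi_a(x):=\tfrac12\chi(x)+\tfrac12\bigl(a-d(x,K_a)\bigr)_+^2
\]
is semiconcave. Each $x\in A$ either lies in $K_a$ or has $\chi(x)>a^2$, so $\chi_a\ge a^2/2$ on $A$. Lemma \ref{lem:convex} gives $X\subset C(\chi_a,a^2/2)$. That is,
\begin{equation}\label{eq:key}
\bigl(a-d(x,K_a)\bigr)_+^2\ge a^2-2r^2-\chi(x)\qquad\text{for all }(x,r)\in X .
\end{equation}

Let $B\subset X$ be bounded, and choose $m>0$ with $2r^2+\chi(x)\le m$ on $B$. If $a^2>m$, then \eqref{eq:key} yields
\[
d(x,K_a)\le a-\sqrt{a^2-m}\le m/a\qquad\text{for all }(x,r)\in B .
\]
Letting $a\to\infty$, we see that the projection of $B$ to $Y$ is totally bounded. The heights on $B$ lie in a compact subinterval of $(0,\infty)$. By \eqref{eq:cosh}, $B$ is totally bounded. As $X$ is complete, it is proper.

We also have $X\subset C(0,1)=\{r\ge1\}$. If a ray in $X$ were not vertical, all its long initial segments would satisfy \eqref{eq:circle} with the same constants. This is impossible, because the part of that semicircle with $r\ge1$ has finite hyperbolic length. So all rays in $X$ go vertically upward, and by \eqref{eq:cosh} they are asymptotic to each other.
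\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}\label{ssec:criterion}

(1)$\Rightarrow$(2): Choose compact sets $S_1\subset S_2\subset\cdots$ whose interiors cover $G$, and $(S_k,2^{-k})$-triples $(Y_k,o_k,C_k)$. Let $Y$ be the $\ell^2$-product of the $(Y_k,o_k)$, with base point $o=(o_k)$. It has compact hulls by Lemma \ref{lem:hulls}. The series $\sum d(o_k,go_k)^2$ converges uniformly on compact subsets of $G$, so $G$ acts continuously on $Y$. Set
\[
\chi(x):=\sum_k\bigl(1-d(x_k,C_k)\bigr)_+^2 .
\]
By (b), $\chi(x)\le d(x,o)^2$, and $\sqrt\chi$ is $1$-Lipschitz. The coordinates of a unit speed geodesic have speeds $\lambda_k$ with $\sum\lambda_k^2=1$. By Lemma \ref{lem:semi}(1), the $k$-th term minus $\lambda_k^2s^2$ is concave along it. Thus $\chi$ is semiconcave. By (c), each term of $\chi(go)$ equals $1$ for $g$ outside a compact set. Hence $\chi(go)\to\infty$.

(2)$\Rightarrow$(3): Let $Y$ and $\chi$ be given, with $\chi(go)\to\infty$. Proposition \ref{prop:proper}, applied to $A=Go$, gives a proper, $G$-invariant, closed convex set $X\subset P(Y)$ with at most one ideal point. For each $k$, the point $(go,1)$ lies in $C(\chi,k)$ for all $g$ outside a compact set. By Lemma \ref{lem:convex}, the action is proper and \eqref{eq:escape} holds. Since $G$ is non-compact, $X$ is unbounded, and so has an ideal point.

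(3)$\Rightarrow$(1): The sets $C_k:=\conv((G\setminus S_k)o)$ are non-empty and decreasing, and their intersection is empty. As $X$ is proper, $d(o,C_k)\to\infty$. Dividing the metric by $d(o,C_k)$ turns $(X,o,C_k)$ into an $(S,\epsilon)$-triple when $k$ is large. \qed

\medskip

The last step shows that a group with (C) has $(S,\epsilon)$-triples whose underlying spaces are proper.

\section{Multiply warped products}

We prove parts (1) and (2) of Theorem \ref{thm:permanence}.

\subsection{Warping by several functions}\label{ssec:warp}

Let $Z$ be a proper $\CAT(0)$-space, and $Y$ a complete $\CAT(0)$-space with compact hulls. Let $(u_q)_{q\in I}$ be a finite family of convex $1$-Lipschitz functions on $Z$. Set
\[
B:=Z\times(-\infty,0],\qquad f_q(z,t):=(u_q(z)+t)_+ .
\]
For $\delta\ge0$, let $d_I^\delta$ be the length pseudo-distance on $B\times Y^I$ in which a Lipschitz curve $(b,(x_q))$ has speed
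\[
\Bigl(|b'|^2+\sum_{q\in I}(f_q(b)+\delta)^2|x_q'|^2\Bigr)^{1/2}.
\]
Write $d_I:=d_I^0$, and let $W_I$ be the completion of the associated metric space.

\begin{lem}\label{lem:warp}
$W_I$ is a complete $\CAT(0)$-space with compact hulls.
\end{lem}

\begin{proof}
Fix $\delta>0$. We show by induction on $|I|$ that $W_I^\delta:=(B\times Y^I,d_I^\delta)$ is a complete $\CAT(0)$-space. This is clear for $I=\emptyset$. Assume it for $I$. By Theorem \ref{thm:AB}(1), we can add one more factor once we know that $h:=u(z)+t$ is convex on $W_I^\delta$ for every convex $1$-Lipschitz function $u$ on $Z$.

Let $\pi$ be the nearest point projection of $B\times\mathbb R$ onto the convex set $\{(z,t,\rho)\mid u(z)+t\le\rho\}$. If $\pi(z,t,\rho)=(z',t',\rho')$, then we claim
\begin{equation}\label{eq:acute}
d(z,z')\le t-t' .
\end{equation}
Lowering $t'$ keeps the point in the set, so $t'\le t$. Suppose that $d(z,z')>t-t'$. Move $z'$ toward $z$ by a small $\eta>0$, and lower $t'$ by $\eta$. The point stays in the set, since $u$ is $1$-Lipschitz. Its squared distance to $(z,t,\rho)$ changes by
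\[
-2\eta\,d(z,z')+2\eta(t-t')+2\eta^2<0 .
\]
This contradiction proves \eqref{eq:acute}.

By \eqref{eq:acute}, $f_q(z',t')\le f_q(z,t)$ for every $q\in I$. Therefore $\pi\times\mathrm{id}_{Y^I}$ does not increase lengths in $W_I^\delta\times\mathbb R$. It is a $1$-Lipschitz retraction onto the epigraph of $h$. So the epigraph is convex, and $h$ is convex. The induction is complete.

As $\delta\to0$, the distances $d_I^\delta$ decrease pointwise to $d_I$. Being a length pseudo-distance, $d_I$ has approximate midpoints. Hence $W_I$ is $\CAT(0)$ (Theorem II.3.9 in \cite{BH}).

Let $D\subset Y$ be compact and convex. Projecting every $x_q$ to $D$ gives a $1$-Lipschitz retraction of $W_I$ onto the closure of the image of $B\times D^I$. This closure is convex, and it is proper because $B$ is. Every finite subset of $B\times Y^I$ lies in some $B\times D^I$, so Lemma \ref{lem:hulls}(2) finishes the proof.
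\end{proof}

\subsection{Passing from a subgroup to the group}

\begin{prop}\label{prop:fiber}
Let $G$ be countable, and $H\subset G$ a subgroup with (C). Suppose that for every finite $S\subset G$ and every $\epsilon>0$ there are an action of $G$ on a proper $\CAT(0)$-space $Z$, a point $o\in Z$, and a non-empty $H$-invariant closed convex set $C\subset Z$, such that
\begin{enumerate}
\item $d(o,so)\le\epsilon$ for all $s\in S$, and $d(o,C)\ge1$;
\item $o\in gC$ for all but finitely many cosets $gH$.
\end{enumerate}
Then $G$ has (C).
\end{prop}

\begin{proof}
Fix $S$ and $\epsilon$, and take $Z$, $o$, $C$. Let $Q:=G/H$, and denote the trivial coset by $e$. Choose a section $\tau\colon Q\to G$ with $\tau(e)=1$. Put
\[
\beta(g,q):=\tau(gq)^{-1}g\,\tau(q)\in H,\qquad u_q:=d(\,\cdot\,,\tau(q)C).
\]
Then $\beta$ is a cocycle, $u_{gq}(gz)=u_q(z)$, and $I_0:=\{q\mid u_q(o)>0\}$ is finite. Since $H$ has (C), it has a triple $(Y,p,D)$ such that
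\begin{equation}\label{eq:small}
\sum_{q\in I_0}u_q(o)^2\,d(p,\beta(s,q)p)^2\le\epsilon^2\qquad\text{for all }s\in S .
\end{equation}

Let $Z_0$ be the set of points at which all but finitely many $u_q$ vanish. It is convex and $G$-invariant, and contains $o$. We replace $Z$ by the closure of $Z_0$, restrict the $u_q$ to it, and use the notation of Section \ref{ssec:warp}.

For finite sets $I\subset J\subset Q$, setting the new coordinates equal to $p$ embeds $W_I$ isometrically in $W_J$; indeed, forgetting them is a $1$-Lipschitz left inverse. Let $W$ be the completion of the union of all $W_I$. By Lemmas \ref{lem:warp} and \ref{lem:hulls}(2), it is a $\CAT(0)$-space with compact hulls.

We define an action on $W$. Equip $V:=Z_0\times(-\infty,0]\times Y^Q$ with the pseudo-distance $\sup_Id_I$. At a point of $V$, all but finitely many $f_q$ vanish, and changing the corresponding coordinates gives a point at distance zero. So every point of $V$ is at distance zero from one with $x_q=p$ for all but finitely many $q$. This gives a distance-preserving map $V\to W$ with dense image. The group $G$ acts on $V$ by
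\[
g(z,t,x):=(gz,t,gx),\qquad (gx)_{gq}:=\beta(g,q)x_q .
\]
The element $g$ carries $d_I$ to $d_{gI}$. Hence the action induces an isometric action on $W$.

Let $w:=(o,0,(p)_{q\in Q})$. To join $w$ to $sw$, first move from $o$ to $so$, and then move all fiber coordinates simultaneously. By \eqref{eq:small}, we get $d(w,sw)\le2\epsilon$ for $s\in S$.

Let $E\subset W$ be the closure of the image of $\{x_e\in D\}$. It is convex, since projecting $x_e$ to $D$ gives a $1$-Lipschitz retraction onto it. We have $f_e(o,0)\ge1$, and $f_e$ is $\sqrt2$-Lipschitz. Along a curve from $w$ of $d_{\{e\}}$-length less than $1/4$, we thus have $f_e>1/2$, and $x_e$ moves by less than $1/2$. As $d(p,D)\ge1$, it follows that $d(w,E)\ge1/4$.

It remains to see that $gw\in E$ for all but finitely many $g$. Put $q:=g^{-1}e$. If $q\notin I_0$, then $f_e(go,0)=u_q(o)=0$, so $gw\in E$. Now fix $q\in I_0$. The $e$-coordinate of $gw$ is $g\tau(q)p$, and $g\mapsto g\tau(q)$ maps $\{g\mid g^{-1}e=q\}$ injectively into $H$. So this coordinate lies in $D$ for all but finitely many such $g$.

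After rescaling by $4$, $(W,w,E)$ is an $(S,8\epsilon)$-triple.
\end{proof}

\subsection{Proof of Theorem \ref{thm:permanence}(1) and (2)}

For (1), apply Proposition \ref{prop:fiber} with $H=N$, using the proper triples for $G/N$ from Section \ref{ssec:criterion}.

For (2), let $G$ act on a proper space $Y$, with $Go$ of finite growth rate, and let $H$ be the stabilizer of $o$. Lemma \ref{lem:semi}(2) for $A=Go$ gives an $H$-invariant semiconcave function $\chi$. The space $P(Y)$ is proper, and the convex sets $C(\chi,k)$ are $H$-invariant. Their distance from $(o,1)$ tends to infinity with $k$. If $(o,1)\notin gC(\chi,k)$, then
\[
c\,d(o,go)=c\,d(o,g^{-1}o)\le\chi(g^{-1}o)<k,
\]
which holds for only finitely many cosets $gH$. After rescaling, Proposition \ref{prop:fiber} applies. \qed

\section{Actions induced from cones}

We prove the rest of Theorem \ref{thm:permanence}, and Theorem \ref{thm:me}.

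\subsection{Triples with a fixed point}

\begin{lem}\label{lem:cone}
If $G$ has (C), then for all $S$ and $\epsilon$ it has an $(S,\epsilon)$-triple $(Y,o,C)$ such that $Y$ is separable and $G$ fixes a point $z\in C$ with $d(o,z)=1$.
\end{lem}

\begin{proof}
Take an $(S,2\epsilon/\pi)$-triple $(Y',o',C')$ and multiply its metric by $\pi/2$. Then $(K(Y'),(1,o'),K(C'))$ is an $(S,\epsilon)$-triple, and the vertex serves as $z$. For separability, restrict to the closed convex hull of $z$ and the orbit.
\end{proof}

Let a countable group $G$ act on a standard probability space $(\Omega,\mu)$ preserving $\mu$. Let $\alpha\colon G\times\Omega\to L$ be a measurable cocycle into a group $L$, so that $\alpha(g'g,\omega)=\alpha(g',g\cdot\omega)\alpha(g,\omega)$. If $L$ acts with a fixed point on a separable complete $\CAT(0)$-space $Y$, then
\begin{equation}\label{eq:induced}
(gf)(g\cdot\omega):=\alpha(g,\omega)f(\omega)
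\end{equation}
defines an isometric action of $G$ on $L^2(\Omega,Y)$. We identify points of $Y$ with constant maps.

\begin{prop}\label{prop:cocycle}
Suppose that $L$ has (C), and that there is $c\in(0,1)$ such that, for every compact $A\subset L$,
\[
\mu\{\omega\mid\alpha(g,\omega)\notin A\}\ge c\qquad\text{for all but finitely many }g\in G .
\]
Then $G$ has (C).
\end{prop}

\begin{proof}
Given a finite $S\subset G$ and $\epsilon>0$, choose a compact $T\subset L$ with $\mu\{\alpha(s,\cdot)\notin T\}\le\epsilon^2$ for all $s\in S$. Let $(Y,o,C)$ be a $(T,\epsilon)$-triple for $L$ as in Lemma \ref{lem:cone}. The orbit $Lo$ has diameter at most $2$. Hence, in $L^2(\Omega,Y)$,
\[
d(o,so)^2=\int d(o,\alpha(s,\omega)o)^2\,d\mu\le5\epsilon^2\qquad(s\in S).
\]
The function $u(f):=\int d(f(\omega),C)\,d\mu$ is convex and $1$-Lipschitz, with $u(o)=1$ and $u(z)=0$. We have $d(lo,C)\le d(lo,z)=1$ for all $l\in L$, and $d(lo,C)=0$ for $l$ outside a compact set. So $u(go)\le1-c$ for all but finitely many $g$. The convex set $\{u\le1-c\}$ is at distance at least $c$ from $o$, and $L^2(\Omega,Y)$ has compact hulls. Since $c$ does not depend on $S$ and $\epsilon$, the group $G$ has (C).
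\end{proof}

\subsection{Proof of Theorem \ref{thm:permanence}(3) and (4)}\label{ssec:me}

For (3), a finite set $S$ lies in a subgroup $H$ with (C). Take an $(S,\epsilon)$-triple $(Y,o,C)$ for $H$ as in Lemma \ref{lem:cone}. The induced $G$-set $(G\times Y)/H$ is a disjoint union of copies $gY$ of $Y$. Identifying all the points $gz$ gives a complete $\CAT(0)$-space with a $G$-action. It has compact hulls, because a finite subset lies in a finite wedge of compact convex sets containing $z$. The union of $C$ and the copies $gY$ with $g\notin H$ is closed and convex. It is at distance $1$ from $o$, and contains $go$ for all but finitely many $g$.

For (4), recall that $G$ and $H$ are \emph{measure equivalent} if they have commuting, free, measure-preserving actions on a non-zero standard measure space $(\Sigma,m)$, each with a fundamental domain of finite measure (cf.~\cite{Fu}). Let $\Omega$ be a fundamental domain for $H$, with normalized measure $\mu$. Define $\alpha(g,\omega)\in H$ by the condition
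\[
g\cdot\omega:=\alpha(g,\omega)g\omega\in\Omega .
\]
This gives a measure-preserving action of $G$ on $\Omega$ and a cocycle $\alpha$. For $h\in H$, the set $\{\alpha(g,\cdot)=h\}$ has $m$-measure $m(g\Omega\cap h^{-1}\Omega)$. Up to arbitrarily small measure, $\Omega$ and $h^{-1}\Omega$ are covered by finitely many translates of a fundamental domain for $G$. Therefore
\begin{equation}\label{eq:prob}
\mu\{\alpha(g,\cdot)\in A\}\to0\quad\text{as }g\to\infty,\qquad\text{for every finite }A\subset H .
\end{equation}
If $H$ has (C), then so does $G$, by Proposition \ref{prop:cocycle}. \qed

\subsection{Proof of Theorem \ref{thm:me}}

Let $G$, $H$, $\Sigma$, $\Omega$ and $\alpha$ be as in the proof of (4) above. Let $H$ act on a complete $\CAT(0)$-space $Y$, which we may take to be separable, and fix $p\in Y$. For $\lambda>0$, let $\lambda Y$ be the rescaled space, and $z$ the vertex of $K(\lambda Y)$. By \eqref{eq:induced}, $G$ acts on $Y_\lambda:=L^2(\Omega,K(\lambda Y))$. Put $o_\lambda:=(1,p)$.

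For each $g$, dominated convergence gives $d(o_\lambda,go_\lambda)\to0$ as $\lambda\to0$. Exhaust $G$ by increasing finite sets $S_k$, and choose $\lambda_k$ such that $S_k$ moves $o_{\lambda_k}$ by at most $4^{-k}$. Then $G$ acts on the $\ell^2$-product $\widehat Y$ of the spaces $(2^kY_{\lambda_k},o_{\lambda_k})$.

If $H$ acts properly on $Y$, then \eqref{eq:prob} shows that $d(o_\lambda,go_\lambda)\to2$ as $g\to\infty$, for each $\lambda$. So $G$ acts properly on $\widehat Y$. This proves (2).

Now assume that $H$ has no fixed point in $Y$, so that its orbits are unbounded. We claim that $z$ is the only $G$-fixed point of $Y_\lambda$. Let $f$ be a fixed point. The formula $F(h\omega):=hf(\omega)$, for $h\in H$ and $\omega\in\Omega$, defines an $H$-equivariant map $F\colon\Sigma\to K(\lambda Y)$. It is $G$-invariant almost everywhere, because
\[
F(g\omega)=\alpha(g,\omega)^{-1}f(g\cdot\omega)=f(\omega).
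\]
So $F$ descends to $G\backslash\Sigma$, which carries a finite $H$-invariant measure. If $f\ne z$, restrict this measure to $\{F\ne z\}$ and push it forward by the $Y$-coordinate of $F$. We get a non-zero finite $H$-invariant Borel measure on $Y$. A ball carrying more than half of the mass meets all its translates. Then the $H$-orbits are bounded, a contradiction. The claim follows.

The circumcenter of the bounded orbit $Go_\lambda$ is fixed by $G$, so it is $z$. The orbit thus has circumradius $1$, and diameter at least $1$. Consequently the orbit of the base point of $\widehat Y$ has diameter at least $2^k$ for every $k$, and $G$ has no fixed point in $\widehat Y$. This proves (1). \qed

\section{The example of linear groups}

We show that countable linear groups have (C), and complete the proof of Theorem \ref{thm:main}.

\subsection{Values of polynomials}

Let $k$ be one of the local fields $\mathbb R$, $\mathbb Q_p$, $\mathbb F_p((s))$, with its normalized absolute value extended to an algebraic closure. Let $\nu$ be the normalized Haar measure on the unit ball of $k$. For a polynomial $P$, let $\|P\|$ be the largest absolute value of a coefficient. The next lemma is a standard estimate with the Mahler measure.

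\begin{lem}\label{lem:poly}
There is $\kappa\ge1$ such that every $P\in k[t_1,\dots,t_d]$ of total degree at most $D$ satisfies
\[
\nu^d\{\,t\mid |P(t)|\ge\kappa^{-dD}\|P\|\,\}\ge2^{-d}.
\]
\end{lem}

\begin{proof}
For $\zeta$ algebraic over $k$, put $\theta_\zeta(t):=|t-\zeta|/\max\{1,|\zeta|\}$. On the unit ball, $\theta_\zeta\le2$. If $\theta_\zeta(t)\le r<1/2$ there, then $|\zeta|\le2$ and $|t-\zeta|\le2r$. So $\nu\{\theta_\zeta\le r\}=O(r)$ uniformly in $\zeta$, and
\[
b:=\sup_\zeta\int|\log\theta_\zeta|\,d\nu<\infty .
\]

Let $d=1$ and $P=a\prod(t-\zeta_i)\ne0$. Put $M:=|a|\prod\max\{1,|\zeta_i|\}$. Then $\|P\|\le2^DM$ and $\int|\log(|P|/M)|\,d\nu\le bD$. By Markov's inequality, $|P|\ge e^{-2bD}M$ on a set of measure at least $1/2$. We take $\kappa:=2e^{2b}$.

For $d>1$, view $P$ as a polynomial in $t_d$. One of its coefficients $P_j(t_1,\dots,t_{d-1})$ has $\|P_j\|=\|P\|$. Apply the induction hypothesis to $P_j$, then the case $d=1$, and use Fubini's theorem.
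\end{proof}

We consider a ring $\Lambda$ with a finite family $(k_v)$ of local fields containing it. Either $\Lambda=\mathbb Z[1/m]$, with the fields $\mathbb R$ and $\mathbb Q_p$ for $p\mid m$, or $\Lambda=\mathbb F_p$, with the field $\mathbb F_p((s))$. In both cases:
\begin{enumerate}
\item[(i)] every non-zero $a\in\Lambda$ has $|a|_v\ge1$ for some $v$;
\item[(ii)] a subset of $\Lambda$ that is bounded in every $k_v$ is finite.
\end{enumerate}
Fix $d\ge0$, a constant $\kappa$ valid for all the $k_v$, and elements $\rho_v\in k_v$ with $|\rho_v|_v\ge2\kappa^d$. Let $\mu$ be the normalized Haar measure on
\[
\Omega:=\prod_v\{\,t\in k_v\mid |t|_v\le|\rho_v|_v\,\}^d .
\]

\begin{lem}\label{lem:finite}
For every $M>0$, all but finitely many $P\in\Lambda[t_1,\dots,t_d]$ satisfy
\[
\mu\{\,\omega\mid \max_v|P(\omega_v)|_v>M\,\}\ge2^{-d}.
\]
\end{lem}

\begin{proof}
Suppose that $P\ne0$ violates the inequality, and let $D$ be its total degree. Lemma \ref{lem:poly}, applied to $P_v(t):=P(\rho_vt)$, gives $\|P_v\|_v\le M\kappa^{dD}$ for every $v$. Let $a$ be a non-zero coefficient of $P$ in degree $D$. By (i), choose $v$ with $|a|_v\ge1$. Then $(2\kappa^d)^D\le\|P_v\|_v$, so $2^D\le M$. Thus $D$ is bounded in terms of $M$. So is $\|P\|_v\le\|P_v\|_v$, for every $v$. By (ii), there are only finitely many such $P$.
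\end{proof}

\subsection{Random specialization}

\begin{prop}\label{prop:linear}
Every countable subgroup $G$ of $GL(n,R)$, with $R$ a commutative ring, has (C).
\end{prop}

\begin{proof}
By Theorem \ref{thm:permanence}(3), we may assume that $G$ and $R$ are finitely generated.

Suppose first that $R$ is a domain. Adding the diagonal entry $(\det g)^{-1}$, we may assume that $G\subset SL(n,R)$ with $n\ge2$. By Noether normalization, after inverting an integer in characteristic zero, $R$ is a finite module over a polynomial ring $R_0=\Lambda[t_1,\dots,t_d]$, with $\Lambda$ as above. Choose $e_1,\dots,e_r\in R$ forming a basis of the fraction field of $R$ over that of $R_0$. There is a non-zero $h\in R_0$ with $hR\subset\bigoplus R_0e_i$. With $N:=nr$, restriction of scalars embeds $G$ in $SL(N,R_0[1/h])$, in such a way that $hg$ has all its entries in $R_0$ for every $g\in G$.

Put $L:=\prod_vSL(N,k_v)$. This group acts properly and cocompactly on a proper $\CAT(0)$-space, the product of the symmetric space and Bruhat--Tits buildings of its factors. By cocompactness, a maximal $1$-separated subset of this space has finite growth rate. The function of Lemma \ref{lem:semi}(2) for this subset is Lipschitz, so it tends to infinity on the whole space. Hence $L$ has (C), by Theorem \ref{thm:criterion}.

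For almost every $\omega\in\Omega$ we have $h(\omega_v)\ne0$ for all $v$. Evaluation at such an $\omega$ is a homomorphism $\alpha(\cdot,\omega)\colon G\to L$. Thus $\alpha$ is a cocycle over the trivial action on $\Omega$.

Let $A\subset L$ be compact. The functions $|h(\omega_v)|_v$ are bounded on $\Omega$. So there is $M$ such that $\alpha(g,\omega)\in A$ implies $\max_v|P(\omega_v)|_v\le M$ for every entry $P$ of $hg$. For only finitely many $g$ are all these entries among the exceptions in Lemma \ref{lem:finite}. For every other $g$, we have $\mu\{\alpha(g,\cdot)\notin A\}\ge2^{-d}$. Proposition \ref{prop:cocycle} shows that $G$ has (C).

In general, $R$ is Noetherian. It has finitely many minimal primes $\mathfrak p_i$, and their intersection is a nilpotent ideal. So the kernel of $G\to\prod_iGL(n,R/\mathfrak p_i)$ is nilpotent, and has (C) by Corollary \ref{cor:haagerup}. The image lies in a finite product of countable groups with (C). Since (C) passes to subgroups by restriction, Theorem \ref{thm:permanence}(1) finishes the proof.
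\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The groups in (1), (2) and (3) have (C) by Proposition \ref{prop:linear}, Corollary \ref{cor:haagerup} and Theorem \ref{thm:permanence}(2), respectively. Property (C) passes to subgroups, and by Theorem \ref{thm:permanence} it is preserved by the other three operations. So every group in $\mathcal G$ has (C), and Theorem \ref{thm:criterion} provides $X$.

An element of infinite order has no fixed point in $X$, because the action is proper. It has no axis, because $X$ has only one ideal point. Hence it is parabolic. \qed

\end{document}
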